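\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}
\title{Hyperbolization preserving the rational homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed oriented manifold of dimension $2m\geq 4$ with $b_1=b_2=0$, zero signature, and $(-1)^m\chi\geq 0$ has the rational homotopy type of a closed aspherical manifold. For these manifolds, asphericity therefore places no restriction on the rational cohomology ring or on Massey products beyond the sign predicted by the Hopf--Thurston conjecture. The proof combines a relative hyperbolization of circle bundles with a refinement of Goodwillie's localization theorem for free loop spaces.
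\end{abstract}

\maketitle

\section{Introduction}

A hyperbolization procedure takes a triangulated closed manifold $M$ and returns a closed aspherical manifold $N$ with a degree one map $N\to M$. The constructions of Gromov \cite{G87}, Davis--Januszkiewicz \cite{DJ91} and Charney--Davis \cite{CD95}, together with their relative versions \cite{DJW01,Be07}, are a very flexible source of aspherical manifolds. The map can be chosen to preserve the stable tangent bundle \cite{DJ91,BRR}. The fundamental groups are also well understood. Lafont and Ruffoni proved that strict hyperbolization yields virtually special groups \cite{LR24}. With Groves and Manning, they proved that its relative version preserves residual finiteness \cite{LR}.

What these procedures do not preserve is homology. The map $N\to M$ is surjective in homology, but its kernel grows with the triangulation. For complexes this loss can be avoided: by the Kan--Thurston theorem \cite{KT76} every connected complex has the homology of an aspherical one; see \cite{Ha86,Le13} for refinements. For closed manifolds there is a conjectural restriction. The Hopf--Thurston conjecture asserts that a closed aspherical $2m$-manifold satisfies $(-1)^m\chi\geq 0$.

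In this paper we ask whether there are any other restrictions. The closest results in the literature realize particular homology types. These include rational homology spheres of odd dimension \cite{Sz83}, rational and integral homology $4$-spheres \cite{Lu88,RT05}, and homology copies of certain connected sums of $S^2\times S^2$ \cite{Ba26}. We obtain a general realization theorem in even dimensions.

Let $M$ be a closed connected oriented $2m$-manifold with $b_1(M)=0$. Its minimal Sullivan model is realized by a simply connected rational space $M_\qq$, and there is a map $M\to M_\qq$ inducing an isomorphism on rational homology. We call $M_\qq$ the \emph{rational homotopy type} of $M$. It determines the rational cohomology ring and all Massey products. We write $\sigma(M)$ for the signature, which is zero by convention when $m$ is odd.

\begin{introtheorem}\label{thm:A}
Let $M$ be a closed connected oriented manifold of dimension $2m\geq 4$ with $b_1(M)=b_2(M)=0$ and $\sigma(M)=0$. If $(-1)^m\chi(M)\geq 0$, then there are a closed smooth aspherical $2m$-manifold $N$ and a map $N\to M_\qq$ inducing an isomorphism on rational homology.
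\end{introtheorem}

No stabilization of $M$ is needed, and the borderline case $\chi(M)=0$ is included. An aspherical manifold realizing a type with the opposite sign would contradict the Hopf--Thurston conjecture. Theorem~\ref{thm:A} is deduced from the following statement, which allows non-zero signature and cohomology in degree two.

\begin{introtheorem}\label{thm:B}
Let $M$ be a closed connected oriented manifold of dimension $2m\geq 8$ with $b_1(M)=0$ and $(-1)^m\chi(M)\geq 0$. Let $A\subseteq H^*(M;\qq)$ be a graded subalgebra with $A^2=H^2(M;\qq)$ and $A^{2m}=0$. Then there are a closed smooth aspherical $2m$-manifold $N$ and a degree one map $f\colon N\to M_\qq$ such that the following hold.
\begin{enumerate}
\item The map $f$ is an isomorphism on $H_k(-;\qq)$ for all $k\neq m$.
\item $b_m(N)\leq 2\,(b_m(M)-\dim A^m)$.
\end{enumerate}
In particular, if $\dim A^m=b_m(M)/2$, then $f$ is an isomorphism on rational homology.
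\end{introtheorem}

The proof has two parts. First, the total space of a circle bundle can be hyperbolized, relative to an aspherical boundary, with no change in homology. The extra homology created by hyperbolizing the base is removed by twisting along the fibers.

Second, $M$ is replaced by a union of three circle bundles and one product $F\times P$, where $P$ is a pair of pants and $F$ is handled by induction on the dimension. We do not assume that $M$ has any symmetry. The circles come from its free loop space. Goodwillie's theorem \cite{Go85} implies that some circle bundle maps to $M_\qq$ with degree one. The main point is to find such a bundle whose middle Betti number is no larger than that of $M$.

These results fall short of a full Kan--Thurston theorem for even-dimensional manifolds. The coefficients are rational. A non-zero signature costs $|\sigma(M)|$ extra classes in the middle dimension. Manifolds whose top class is a polynomial in classes of degree two, such as K\"ahler manifolds, are not covered. Also, our groups contain $\zz^2$, so this is not a strict hyperbolization.

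\subsubsection*{Applications}
In \S\ref{sec:applications} we deduce that in dimension $4k+2$ every rational homotopy type of a closed oriented manifold with $b_1=b_2=0$ and $\chi\leq 0$ contains an aspherical manifold. We also show that for every closed oriented $M$ of even dimension at least $4$ with $b_1(M)=0$, one of $M\times S^4$ and $M\times S^6$ has the rational homotopy type of an aspherical manifold.

\subsection*{Outline}
In \S\ref{sec:preliminaries} we recall some facts from surgery theory and prove a gluing lemma. In \S\ref{sec:bundles} we hyperbolize circle bundles and their sums. In \S\ref{sec:types} we construct a sum of circle bundles with the required homology and prove Theorems~\ref{thm:A} and~\ref{thm:B}. The applications are in \S\ref{sec:applications}.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Rational spaces and surgery}\label{sec:surgery facts}
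Manifolds are compact and smooth, and homology has rational coefficients, unless we say otherwise. \emph{Framed} means stably framed. Asphericity and $\pi_1$-injectivity are understood componentwise. For $R=\zz$ or $\qq$, an \emph{$R$-homology cobordism} is a cobordism, trivial on the boundary, such that the inclusions of both ends induce isomorphisms on $H_*(-;R)$.

Let $E$ be a simply connected rational space; see \cite{FHT}. We use the following standard facts.
\begin{itemize}
\item[(R1)] For $k>0$, the framed bordism group of $E$ is $\pi_k^s\oplus H_k(E)$, and $\pi_k^s$ is finite.
\item[(R2)] A map to $E$ extends from one end of a $\qq$-homology cobordism to the whole cobordism.
\item[(R3)] Let $X\to E$ be a map with $X$ simply connected and $H_k(E,X)=0$ for $k\leq r$, where $r\geq 2$. For $k=r$ and $k=r+1$, each class in $\ker(H_k(X)\to H_k(E))$ has a non-zero multiple represented by a sphere that is null-homotopic in $E$. Indeed, the rational relative Hurewicz map is onto in degrees $r+1$ and $r+2$.
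\item[(R4)] In a framed $n$-manifold $X$, framed surgery can be performed on any homotopy class of $j$-spheres with $2j<n$. Suppose that its homology class $c$ is non-zero. If $n=2j+1$, suppose also that $c$ has non-zero intersection number with a class in $H_{j+1}(X)$. Then the surgery replaces $H_j(X)$ by $H_j(X)/\langle c\rangle$ and does not change lower homology; see \cite[\S\S5--6]{KM63}.
\end{itemize}

\begin{lemma}\label{lem:cobordant}
Let $M$ and $M'$ be closed framed manifolds of dimension $2m\geq 6$ that are framed boundaries. Let $M\to E$ and $M'\to E$ be homology isomorphisms sending the fundamental classes to the same class. Then $M$ and $M'$ are $\qq$-homology cobordant.
\end{lemma}
\begin{proof}
By (R1) there is a framed cobordism $W\to E$ between them, and we may assume that $W$ is simply connected. The kernel $K_j$ of the surjection $H_j(W)\to H_j(E)$ is isomorphic to $H_j(W,M)$ and to $H_j(W,M')$. By duality, $K_j$ and $K_{2m+1-j}$ are dual under the intersection pairing. So (R3) and (R4) allow us to kill $K_2,\dots,K_m$ in turn. After that all $K_j$ vanish.
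\end{proof}

\subsection{Spaces with faces}
A \emph{space with faces} is a compact polyhedron $X$ with a finite family of subpolyhedra $F_1,\dots,F_r$. A subpolyhedron $Y$ inherits the faces $Y\cap F_i$. In the universal cover of a component of $X$, a \emph{wall} is a component of the preimage of a face.

We call $X$ \emph{right-angled} if it is aspherical and every finite family of pairwise intersecting walls has non-empty contractible intersection. In particular each wall is contractible, so the faces are aspherical and $\pi_1$-injective. A subpolyhedron $C$ is \emph{convex} if $X$ is right-angled after $C$ is added to the list of faces. These are versions of the conditions used for reflection groups \cite{Da83} and for Haken manifolds \cite{FR11}.

The following properties are immediate from the definitions.
\begin{itemize}
\item A convex subpolyhedron is right-angled, and convexity is transitive.
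\item A product of right-angled spaces is right-angled, with the faces coming from either factor. The same holds for fiber bundles whose structure group preserves the faces of the fiber, since the universal cover is a product.
\item Being right-angled is invariant under homotopy equivalences that restrict to homotopy equivalences on all intersections of faces.
\end{itemize}

\begin{lemma}\label{lem:gluing}
Let $X=X_1\cup X_2$ be a space with faces such that $C=X_1\cap X_2$ is convex in $X_1$ and in $X_2$. Then $X$ is right-angled, and $X_1$ and $X_2$ are convex in $X$.
\end{lemma}
\begin{proof}
The universal cover of a component of $X$ is a tree of contractible spaces over the Bass--Serre tree $\cT$. Hence it is contractible.

A wall $G$ is a union of walls of vertex spaces. Each of these meets an adjacent edge space in at most one of its walls, and that wall lies in exactly one wall on the other side. So the graph recording how the pieces of $G$ are glued immerses in $\cT$, and it is therefore a subtree $\cT_G$. Over each cell of $\cT_G$, the wall $G$ consists of a single wall.

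Suppose that $G$ and $G'$ meet over a vertex $v$, and let $e$ be an edge at $v$ in $\cT_G\cap\cT_{G'}$. In the vertex space, $G$, $G'$ and the edge space of $e$ intersect pairwise, so they have a common point. It follows that $G$ and $G'$ meet over every cell of $\cT_G\cap\cT_{G'}$.

Now take a finite family of pairwise intersecting walls. Their subtrees intersect pairwise, so they intersect in a non-empty subtree $\cT_0$. Over each cell of $\cT_0$ the walls intersect pairwise, and so their intersection there is contractible. The total intersection is a tree of contractible spaces, hence contractible. If all the walls meet a given vertex space, then its vertex lies in $\cT_0$, and they have contractible intersection in that space. This proves that $X_1$ and $X_2$ are convex.
\end{proof}

\section{Relative hyperbolization of circle bundles}\label{sec:bundles}

\subsection{Arrangements of tubes}
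Let $\Delta$ be the closed $2$-disc. A \emph{tube} in a compact polyhedron $X$ is a subpolyhedron $T$ with a PL identification $T=D\times\Delta$ such that $D\times\inte\Delta$ is open in $X$. We identify the \emph{core} $D$ with $D\times\{0\}$. For $z\in\Delta$, the map $(x,z')\mapsto (x,z)$ is a \emph{disc operation} of $T$.

An \emph{arrangement} is a finite family of tubes $T_i=D_i\times\Delta$ such that, for $i\neq j$, the disc operations of $T_i$ and $T_j$ preserve $T_i\cap T_j$ and commute there. The other tubes then induce an arrangement on each core. A subpolyhedron is \emph{saturated} if all disc operations preserve it. The \emph{exterior} is
\[
X^\circ=X\setminus\textstyle\bigcup_i D_i\times\inte\Delta,
\]
with faces $X^\circ\cap T_i$. For saturated $Y$ we write $Y^\circ=Y\cap X^\circ$. Shrinking the discs, or splitting a tube into its components, does not affect whether $X^\circ$ is right-angled.

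Let $\triangle^k$ be the simplex with vertices $0,\dots,k$ and barycentric coordinates $x_0,\dots,x_k$. A \emph{folding} $K\to\triangle^k$ is a simplicial map that is injective on each simplex. The \emph{color} of a vertex is its image. An arrangement in $\triangle^k$ for which all subsimplices are saturated pulls back to an arrangement in $K$, for which all subcomplexes are saturated. The next lemma is a variant of Gromov's cylinder construction \cite{G87,DJ91}.

\begin{lemma}\label{lem:pattern}
For each $k\geq1$ there is an arrangement in $\triangle^k$ with the following properties.
\begin{enumerate}
\item Every subsimplex $\tau$ is saturated, and $(\partial\tau)^\circ$ is convex in $\tau^\circ$.
\item On each component of each tube, some coordinate $x_j$ with $j\geq 1$ is positive.
\item If $K\to\triangle^k$ is a folding of a finite complex and $J$ is a subcomplex, then $J^\circ$ is convex in $K^\circ$.
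\end{enumerate}
\end{lemma}
\begin{proof}
We first deduce (3) from (1), by induction on the number of simplices. If $J\neq K$, choose a maximal simplex $\tau$ not in $J$, and let $K'$ be obtained by deleting its interior. Then $(\partial\tau)^\circ$ is convex in $\tau^\circ$ and in $K'^\circ$. By Lemma~\ref{lem:gluing}, $K'^\circ$ is convex in $K^\circ$, and hence so is $J^\circ$. The case $J=K$ follows from the case $J=\varnothing$.

For $k=1$ take the empty arrangement. Given the arrangement in $\triangle^k$, let $S$ be the barycentric subdivision of $\partial\triangle^{k+1}$. Fold it by dimension and pull the arrangement back to $S$. The reflection $\rho$ exchanging the vertices $0$ and $1$ preserves this arrangement. The subcomplex $S_+=\{x_0\geq x_1\}$ of $S$ is a ball, with boundary $S_0=\{x_0=x_1\}$.

Let $R$ be a disc whose boundary is the union of the arc $[0,1]$ and a second arc $\beta$, and let $\Delta\subseteq\inte R$. Consider the ball
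\[
Q=\big(S_+\times[0,1]\big)\cup_{S_0\times[0,1]}\big(S_0\times R\big).
\]
A tube $T$ of $S$ gives the tube $\big((T\cap S_+)\times[0,1]\big)\cup\big((T\cap S_0)\times R\big)$ of $Q$. We add the new tube $S_0\times\Delta$.

By (3), $S_0^\circ$ is convex in $S_+^\circ$. The annulus $R\setminus\inte\Delta$ is right-angled with faces $[0,1]$, $\beta$ and $\partial\Delta$. Applying Lemma~\ref{lem:gluing} to the two products, with $\partial Q$ included among the faces, we see that $(\partial Q)^\circ$ is convex in $Q^\circ$.

Collapse each arc $\{x\}\times\beta$ to a point. Near $S_0\times\beta$ this is the product of $S_0$ with the collapse of a boundary arc of a surface, so the result is again a PL ball. The collapse is a homotopy equivalence on the exterior and on all intersections of faces. The boundary of the new ball is identified with $S$ by $(x,0)\mapsto x$ and $(x,1)\mapsto\rho(x)$. Extend this to a PL homeomorphism with $\triangle^{k+1}$. This gives (1) for the top simplex. For the proper subsimplices, (1) follows from (3) in dimension $k$.

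It remains to check (2). All coordinates are positive in the interior of $\triangle^{k+1}$. A component of a tube either misses $S$ or meets it in $C\cup\rho(C)$, where $C$ is a connected subset of a tube of $S$. By induction, $C$ lies in the open star of the barycenter of a subsimplex $\tau$ with at least two vertices. So $x_j>0$ on $C\cup\rho(C)$ for each vertex $j$ of $\tau\cap\rho(\tau)$. Either $\tau$ has a vertex $j\geq2$ or $\tau$ is the edge $01$. In both cases $\tau\cap\rho(\tau)$ has a vertex $j\geq1$.
\end{proof}

To work relative to the boundary, we cone it off as in \cite{DJW01}.

\begin{lemma}\label{lem:arrangement}
Let $X$ be a PL manifold whose boundary is aspherical or empty. There is an arrangement in $\inte X$ such that each tube is null-homotopic in $X$, and $\partial X$ is convex in $X^\circ$.
\end{lemma}
\begin{proof}
Cone off $\partial X$ with a cone point $v$, and let $K$ be the barycentric subdivision of the result, folded by dimension. Pull back the arrangement of Lemma~\ref{lem:pattern}, and split the tubes into components. Let $O$ be a small open conical neighborhood of $v$ missing the tubes, and identify $K\setminus O$ with $X$. Each tube lies in the open star of a vertex of color at least $1$. This is a contractible subset of $K\setminus\{v\}$, so the tube is null-homotopic in $X$.

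For a subcomplex $J$, put $J^*=\partial X\cup(J^\circ\setminus O)$. We claim that $J^*$ is convex in $J_1^*$ whenever $J\subseteq J_1$. The lemma is the case $J=\varnothing$, $J_1=K$.

As before, it suffices to treat the addition of one simplex $\tau\neq v$ to $J$, assuming the claim for subcomplexes of $J$. This attaches $\tau^\circ\setminus O$ along $C=((\partial\tau)^\circ\setminus O)\cup\lambda$, where $\lambda=\tau\cap\partial X$ is a ball or is empty. Collapsing $\lambda$ to a point shows that $C$ is convex in $\tau^\circ\setminus O$. The set $\lambda$ misses the tubes, so it is convex both in $C$ and in the aspherical space $\partial X$. By Lemma~\ref{lem:gluing}, $C$ is convex in $(\partial\tau)^*=\partial X\cup_\lambda C$, and hence in $J^*$. A second application of Lemma~\ref{lem:gluing} proves the claim.
\end{proof}

\subsection{Replacing the tubes}
We replace the discs of each tube by surfaces of positive genus, twisted along the circle fibers. This is a higher-dimensional form of knot surgery with a fibered knot \cite{FS98}. The use of a monodromy to kill homology is familiar from \cite{CS76}.

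\begin{proposition}\label{prop:bundle}
Let $Z\to X$ be a principal circle bundle, where $\partial X$ is aspherical or empty. Then $Z$ is $\zz$-homology cobordant to an aspherical manifold with $\pi_1$-injective boundary $\partial Z$.
\end{proposition}
\begin{proof}
Take the arrangement of Lemma~\ref{lem:arrangement} and shrink its discs. On each original tube, consider a map that collapses the smaller discs to their centers and is the identity on the boundary. These maps commute. Their composition $c\colon X\to X$ is homotopic to the identity relative to $\partial X$, and it is constant on the discs of all the shrunken tubes.

Replace $Z$ by the isomorphic bundle $c^*Z$. The disc operations now lift canonically, so the preimages $T_i$ of the tubes form an arrangement in $Z$. Its exterior is a circle bundle over $X^\circ$. Since the original tubes are null-homotopic, the bundle has trivializations over them, which we pull back by $c$. Viewing the circle action as a flow $\phi_t$, we obtain the following structure.
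\begin{enumerate}
\item $\partial Z$ is convex in the exterior.
\item The flow preserves the tubes and commutes with the disc operations.
\item There are PL maps $\theta_i\colon T_i\to\rr/\zz$, invariant under all disc operations, with $\theta_i\circ\phi_t=\theta_i+t$.
\end{enumerate}
We remove the tubes one at a time by $\zz$-homology cobordisms, keeping (1)--(3).

Let $D\times\Delta$ be a tube, with map $\theta\colon D\to\rr/\zz$. Its core is a closed PL manifold. By (3), the infinite cyclic cover $\widetilde D$ defined by $\theta$ is homeomorphic to $\theta^{-1}(0)\times\rr$. So $G=H_*(\widetilde D;\zz)$ is finitely generated. The deck transformation $t$ of $G$ therefore satisfies $f(t)=0$ for some monic $f\in\zz[x]$ with $f(0)=\pm1$. Put
\[
f^*(x)=f(0)\,x^{\deg f}f(1/x),\qquad q(x)=1+xf(x)f^*(x).
\]
Then $q(t)$ and $q(t^{-1})$ act as the identity on $G$. Let $B\in GL_g(\zz)$ be the companion matrix of $q$.

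Let $H$ be a $3$-dimensional handlebody of genus $g$, with $\partial H=\Delta\cup\Sigma$ split along a circle. Handle slides and flips generate $GL_g(\zz)$. So there is a PL homeomorphism $h$ of $H$ that fixes $\Delta$ pointwise and induces $B$ on $H_1(H;\zz)$. Pull back the mapping torus of $h$ by $\theta$. We obtain an $H$-bundle $H_D\to D$ whose boundary is the union of $D\times\Delta$ and a $\Sigma$-bundle $\Sigma_D$. Attaching $H_D$ along the tube gives a cobordism that replaces $D\times\Delta$ by $\Sigma_D$.

The integral homology of each of $(H,\Delta)$ and $(H,\Sigma)$ is a copy of $\zz^g$ in a single degree. The monodromy acts on it by a matrix $B'$ equal to $B^{\pm1}$ or its transpose. Up to a unit of $\zz[t^{\pm1}]$, the determinant of $1-tB'$ is $q(t)$ or $q(t^{-1})$. So $1-t\otimes B'$ is invertible on $G\otimes\zz^g$. By the Wang sequence, $D$ has no homology with coefficients in either local system. Hence
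\[
H_*(H_D,D\times\Delta;\zz)=H_*(H_D,\Sigma_D;\zz)=0,
\]
and the cobordism is a $\zz$-homology cobordism.

The other tubes and their maps $\theta_i$ extend over $\Sigma_D$ by pulling back from $D$. Their disc operations lift because they preserve $\theta$. The flow extends by means of the suspension flow of $h$. This gives (2) and (3).

The new exterior is the union of the old one and the restriction of $\Sigma_D$ to $D^\circ$, glued along the face $D^\circ\times\partial\Delta$. This face is right-angled, so $D^\circ$ is right-angled. Since $g\geq1$, the circle $\partial\Sigma$ is convex in $\Sigma$. Thus Lemma~\ref{lem:gluing} gives (1).

When no tubes remain, (1) says that the manifold is aspherical with $\pi_1$-injective boundary. The smooth structure of $Z$ extends over the PL cobordism, because the obstructions lie in its relative cohomology with constant coefficients \cite{HM74}.
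\end{proof}

\subsection{Sums of circle bundles}\label{sec:sums}
Let $Z_i\to X_i$, for $1\leq i\leq r$, be principal circle bundles over closed connected oriented manifolds of dimension $2m-1$. Let $U$ be a connected $(2m-1)$-manifold with boundary. Suppose that we are given orientation-preserving embeddings $U\subseteq X_i$ and trivializations $U\times S^1\subseteq Z_i$.

Let $P$ be a sphere with $r+1$ holes, with boundary circles $c_0,\dots,c_r$. Attach $U\times P$ to the top of $(\bigsqcup Z_i)\times[0,1]$, identifying $U\times c_i$ with $U\times S^1\subseteq Z_i$ for $i\geq1$. This gives a cobordism $W$. We call its upper boundary $M'$ the \emph{sum of the $Z_i$ along $U$}. It is the union of $\partial U\times P$ and $r+1$ circle bundles, with bases $U$ and $X_i\setminus\inte U$.

The surface $P$ is obtained from collars of $c_1,\dots,c_r$ by adding $r-1$ bands. So if $U$ is a ball, then $M'$ is the connected sum of the $Z_i$. If $r=2$, then $W$ is homotopy equivalent to the double mapping cylinder of the two sections $Z_1\leftarrow U\to Z_2$, and
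\begin{equation}\label{eq:chi}
\chi(M')=-\chi(\partial U)=-2\chi(U).
\end{equation}

\begin{proposition}\label{prop:sum}
If $\partial U$ is $\qq$-homology cobordant to an aspherical manifold, then so is $M'$.
\end{proposition}
\begin{proof}
Let $Y$ be a $\qq$-homology cobordism from $\partial U$ to an aspherical manifold $F$. Attaching $Y\times P$ along $\partial U\times P$ gives a $\qq$-homology cobordism from $M'$ to a union of $F\times P$ and circle bundles whose bases have boundary $F$. Apply Proposition~\ref{prop:bundle} to each of these bundles. The result is a union of aspherical manifolds along $\pi_1$-injective copies of $F\times S^1$, so it is aspherical.
\end{proof}

\section{Realizing rational homotopy types}\label{sec:types}

In \S\S\ref{sec:model}--\ref{sec:assembly} we fix $m\geq4$ and a closed connected oriented $2m$-manifold $M$ with $b_1(M)=0$. We also fix a graded subalgebra $A\subseteq H^*(M)$ with $A^2=H^2(M)$ and $A^{2m}=0$. No assumption on $\chi(M)$ is needed yet.

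Let $E$ be a simply connected rational space of finite type, and let $u\in H^2(E)$ be non-zero. The homotopy fiber $T$ of $u\colon E\to K(\qq,2)$ is a rational circle bundle over $E$. We write $\tr\colon H_k(E)\to H_{k+1}(T)$ for the map in its Gysin sequence, and we put
\[
\kappa(E,u)=\dim\ker\big(u\colon H^{m-1}(E)\to H^{m+1}(E)\big).
\]

\subsection{Modifying the free loop space}\label{sec:model}
We start from a variant of the model of Vigu\'e-Poirrier and Burghelea \cite{VB85} for the Borel construction on the free loop space. The computation of its localized cohomology is Goodwillie's theorem \cite{Go85} in this setting. We then kill $u$-torsion while keeping control of the restriction to constant loops.

\begin{proposition}\label{prop:model}
There are a pair $(E,u)$ as above, a map $T\to M_\qq$, and a class $\xi\in H_{2m-1}(E)$ such that $\tr\xi$ maps to $[M]$ and
\[
\kappa(E,u)\leq b_m(M)-\dim A^m.
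\]
\end{proposition}
\begin{proof}
Let $(\Lambda V,d)$ be the minimal model of $M$. Consider triples $(\cE,p,j)$ of the following kind.
\begin{itemize}
\item $(\cE,\delta)$ is a free commutative differential graded algebra of finite type, with generators in degrees at least $2$. One generator is a cocycle $u$ of degree $2$.
\item $p\colon\Lambda V\to\cE/(u)$ and $j\colon\cE\to\Lambda V[u]$ are morphisms with $j(u)=u$ and $\bar\jmath\circ p=\mathrm{id}$. Here $\bar\jmath$ is the reduction of $j$ modulo $u$.
\end{itemize}
Call the triple \emph{admissible} if $j^*H^*(\cE)\subseteq A[u]$. Since $H^*(M)[u]$ has no $u$-torsion, this can be checked after inverting $u$.

\smallskip
\emph{Step 1: an admissible triple exists.}
Let $sV$ be a copy of $V^{\geq3}$ with degrees lowered by one. Define a derivation $s$ of degree $-1$ on $\Lambda(V\oplus sV)$ by $v\mapsto sv$ on $V^{\geq3}$, and by zero on $V^2$ and $sV$. Extend $d$ by $d(sv)=-s(dv)$. Since $dV^2=0$, we have $d^2=s^2=ds+sd=0$. Put
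\[
\cE=\qq[u]\otimes\Lambda(V\oplus sV),\qquad\delta=d+us.
\]
Let $p$ be the inclusion, and let $j$ send $sV$ to zero. After inverting $u$, we can replace each generator $sv$ by $\delta v=u\,sv+dv$. Thus
\[
\cE[u^{-1}]=\qq[u^{\pm1}]\otimes\Lambda V^2\otimes\Lambda(V^{\geq3}\oplus\delta V^{\geq3}).
\]
The last factor is acyclic. So the cohomology is generated by $u^{\pm1}$ and $V^2$, and the triple is admissible.

\smallskip
\emph{Step 2: bounding the torsion.}
Choose an admissible triple with $\dim H^{m-1}(\cE)$ minimal. Let $\alpha=[z]\in H^{m-1}(\cE)$ satisfy $u\alpha=0$, and write $uz=\delta w$. Then $w$ is a cocycle modulo $u$. Let $a\in H^m(M)$ be the class of $\bar\jmath(w)$. Changing $z$ by $\delta x$ allows us to change $w$ by $ux$, which does not affect $a$. Changing $w$ by a cocycle changes $a$ by an element of $A^m$. We therefore have a linear map
\[
\varphi\colon\ker\big(u\colon H^{m-1}(\cE)\to H^{m+1}(\cE)\big)\to H^m(M)/A^m,\qquad\alpha\mapsto a.
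\]
We claim that $\varphi$ is injective.

Suppose that $\alpha\neq0$ and $a\in A^m$. The class $j^*\alpha$ is killed by $u$, so it is zero. Write $j(z)=dy$ with $y\in\Lambda V[u]$. Then $j(w)-uy$ is a cocycle whose class is congruent to $a$ modulo $u$. By adding a cocycle to $y$, we arrange that its class is exactly $a$. Define
\[
\cE'=\cE\otimes\Lambda(e),\qquad |e|=m-2,\qquad\delta e=z,\qquad j(e)=y.
\]
After inverting $u$, we can replace $e$ by the cocycle $w-ue$, so that
\[
\cE'[u^{-1}]=\cE[u^{-1}]\otimes\Lambda(w-ue).
\]
Since $j^*[w-ue]=a\in A$, the new triple is admissible. There are no elements of degree one and $m\geq4$, so $\cE'$ and $\cE$ agree in degree $m-1$. Hence $H^{m-1}(\cE')=H^{m-1}(\cE)/\langle\alpha\rangle$. This contradicts minimality and proves the claim.

\smallskip
\emph{Step 3: the class $\xi$.}
Let $E$ be the realization of the Sullivan algebra $\cE$. The class $u$ is non-zero because $j^*u\neq0$. The fiber $T$ has model $\cE/(u)$, and $p$ is realized by a map $T\to M_\qq$. Step~2 gives the bound on $\kappa(E,u)$.

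The functional $x\mapsto\langle\bar\jmath^{\,*}x,[M]\rangle$ on $H^{2m}(T)$ is a class $\zeta\in H_{2m}(T)$ that maps to $[M]$. Since $A^{2m}=0$, admissibility implies that $\zeta$ maps to zero in $H_{2m}(E)$. By the Gysin sequence, $\zeta=\tr\xi$ for some $\xi$.
\end{proof}

\subsection{Circle bundles with small middle homology}
Next we represent $\xi$ by a manifold $X$. We deliberately leave extra homology in degree $m-2$. By duality, this gives $H^{m+1}(X)$ enough room to contain $H^{m+1}(E)$.

\begin{proposition}\label{prop:surgery}
Let $(E,u)$ be any pair as above, and let $\xi\in H_{2m-1}(E)$. Let $C_1$ be a finite simply connected complex of dimension at most $m-1$, with a map to $E$ that pulls $u$ back to zero. Then there are a closed simply connected framed $(2m-1)$-manifold $X$, a principal circle bundle $Z\to X$, and a map $X\to E$ covered by a map $Z\to T$, with the following properties.
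\begin{enumerate}
\item $[Z]$ maps to $\tr\xi$, and $Z$ with the induced framing is a framed boundary.
\item $b_m(Z)=2\kappa(E,u)$.
\item $H_k(T,Z)=0$ for $k\leq m-2$.
\item The map $C_1\to E$ factors through $Z$ up to homotopy.
\item The universal cover $\widetilde Z\to Z$ is finite and is a homology isomorphism.
\end{enumerate}
\end{proposition}
\begin{proof}
By (R1), $\xi$ is represented by a framed manifold $X\to E$. For $2\leq k\leq m+1$, represent a basis of $H_k(E)$ by framed manifolds $Y\to E$, and add each $Y\times S^{2m-1-k}$ to $X$ as a new component. Add also $\partial(U_1\times[0,1])$, where $U_1$ is a regular neighborhood of $C_1$ in $\rr^{2m-1}$. All these components bound over $E$. Now $X$ contains $C_1$, and
\begin{equation}\label{eq:onto}
H_k(X)\to H_k(E)\ \text{ is onto for }k\leq m+1.
\end{equation}
All the surgeries below are on spheres of dimension at most $m-1$, so they can be performed away from $C_1$. The trace of a surgery on a $j$-sphere is obtained from its new end by attaching a handle of index $2m-1-j$. Hence surgeries with $j\leq m-3$ preserve \eqref{eq:onto}.

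First make $X$ connected and simply connected by surgeries with $j\leq1$. Choose $n>0$, divisible by the order of $\pi^s_{2m}$, such that $nu$ pulls back to an integral class on $X$. Replace $X$ by the connected sum of $n$ copies of itself. Let $Z$ be the circle bundle with Euler class $nu$.

The homotopy fiber of $nu$ is again $T$, and its Gysin map is $\frac1n\tr$. Since $[X]$ now maps to $n\xi$, the class $[Z]$ maps to $\tr\xi$. Moreover, $Z$ is framed cobordant to $n$ copies of one manifold, so it is a framed boundary. The class $nu$ stays integral on the trace of any surgery over $E$ with $j\geq2$. Thus the remaining surgeries preserve (1).

By (R3) and (R4), we kill the kernel of $H_j(X)\to H_j(E)$ for $j=2,\dots,m-3$ in turn. Then
\begin{equation}\label{eq:connected}
H_k(E,X)=0\ \text{ for }k\leq m-2.
\end{equation}
We skip degree $m-2$. By \eqref{eq:connected}, fact (R3) still applies to the kernel in degree $m-1$. We kill this kernel by (R4), where the intersection condition holds by Poincar\'e duality. The trace of each such surgery is obtained from either end by attaching an $m$-handle. So these surgeries preserve \eqref{eq:connected}, and they preserve surjectivity in degrees $m-1$ and $m+1$.

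Now $H^{m-1}(E)\to H^{m-1}(X)$ is bijective and $H^{m+1}(E)\to H^{m+1}(X)$ is injective. So the kernel of $u\colon H^{m-1}(X)\to H^{m+1}(X)$ has dimension $\kappa(E,u)$. By duality, the cokernel of $u\colon H^{m-2}(X)\to H^m(X)$ has the same dimension. The Gysin sequence gives (2). The relative Gysin sequence and \eqref{eq:connected} give (3).

The group $H^2(C_1;\zz)$ is torsion-free, so $Z$ is trivial over $C_1$. This gives (4). Finally, the Euler class is non-zero by \eqref{eq:connected}. So $\widetilde Z$ is the circle bundle whose Euler class is the corresponding primitive class, and (5) follows.
\end{proof}

\subsection{Removing the lower homology}\label{sec:assembly}
A bundle obtained from the last two propositions has the right middle Betti number, but its lower homology is that of a modified loop space. We remove this homology by summing along a skeleton with a second bundle that has no middle homology.

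\begin{proposition}\label{prop:decomposition}
There is a sum $M'$ of two circle bundles along a manifold $U$ with the following properties.
\begin{enumerate}
\item $U$ is a regular neighborhood in $\rr^{2m-1}$ of a finite simply connected complex of dimension at most $m-1$.
\item $M'$ is a framed boundary.
\item There is a degree one map $M'\to M_\qq$ that is an isomorphism on $H_k$ for $k\neq m$, and $b_m(M')\leq2(b_m(M)-\dim A^m)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:surgery} to the data of Proposition~\ref{prop:model}, with a point as the auxiliary complex. We get a bundle $Z_1\to X_1$ and a degree one map $f_1\colon Z_1\to M_\qq$, with
\[
b_m(Z_1)\leq2(b_m(M)-\dim A^m).
\]
By attaching cells inductively, choose a finite simply connected complex $C_1$ of dimension at most $m-1$ and a map $C_1\to\widetilde Z_1\to Z_1$ that is an isomorphism on $H_k$ for $k\leq m-1$.

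Apply Proposition~\ref{prop:surgery} again, now to $E=M_\qq\times K(\qq,2)$. Take $u$ from the second factor and $\xi=0$. Map $C_1$ to the first factor through $f_1$. Here $T=M_\qq$ and $\kappa(E,u)=0$. We get a bundle $Z_2\to X_2$ with $b_m(Z_2)=0$, a degree zero map $f_2\colon Z_2\to M_\qq$, and a map $C_1\to Z_2$ compatible with $f_1$ and $f_2$ up to homotopy.

Let $K_k$ be the kernel of $H_k(Z_2)\to H_k(M)$. It vanishes for $k\leq m-3$. By (R3), applied to $\widetilde Z_2$, the spaces $K_{m-2}$ and $K_{m-1}$ have bases represented by spheres that are null-homotopic in $M_\qq$. Let $C$ be the wedge of $C_1$ with these spheres. Map the spheres to $Z_2$ as given, and to $Z_1$ by constant maps. The two resulting maps $C\to M_\qq$ are homotopic. For $k<m$, the map $H_k(C)\to H_k(Z_1)\oplus H_k(Z_2)$ is injective, and
\begin{equation}\label{eq:C}
b_k(C)=b_k(Z_1)+\dim K_k.
\end{equation}

Replace $C$ by a homotopy equivalent polyhedron of the same dimension, and let $U$ be a regular neighborhood of it in $\rr^{2m-1}$. By immersion theory \cite{Hi59}, the map $U\simeq C\to Z_i\to X_i$ is homotopic to an immersion compatible with the framings. Since $2\dim C<2m-1$, we may take it to be an embedding near $C$, and hence on $U$. The lift to $Z_i$ gives a trivialization over $U$.

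Let $M'$ be the sum along $U$, and let $W$ be the cobordism of \S\ref{sec:sums}. The framings extend over $W$, which gives (2). The maps $f_1$ and $f_2$ also extend over $W$, which gives a degree one map $M'\to M_\qq$. By Poincar\'e duality, this map is onto in homology.

The cobordism $W$ is obtained from its lower end by attaching handles of index at most $m$. So it is obtained from $M'$ by attaching handles of index at least $m+1$, and $H_k(M')=H_k(W)$ for $k<m$. The Mayer--Vietoris sequence gives
\begin{equation}\label{eq:betti}
b_k(M')=b_k(Z_1)+b_k(Z_2)-b_k(C)\qquad(k<m).
\end{equation}
By \eqref{eq:C}, this equals $b_k(Z_2)-\dim K_k$, which is at most $b_k(M)$. Therefore $H_k(M')\to H_k(M)$ is an isomorphism for $k<m$, and by duality also for $k>m$.

A closed oriented $2m$-manifold satisfies $(-1)^mb_m=\chi-2\sum_{k<m}(-1)^kb_k$. Since $\chi(Z_i)=0$, equation \eqref{eq:chi} can be written as $\chi(M')=\chi(Z_1)+\chi(Z_2)-2\chi(C)$. Combining this with \eqref{eq:betti}, we get
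\[
b_m(M')=b_m(Z_1)+b_m(Z_2)=b_m(Z_1).\qedhere
\]
\end{proof}

\subsection{Proofs of the main theorems}
To apply Proposition~\ref{prop:sum} we must hyperbolize $\partial U$. This is done by induction on the dimension.

\begin{proposition}\label{prop:boundary}
Let $k\geq3$, and let $U$ be a regular neighborhood in $\rr^{2k+1}$ of a finite simply connected complex of dimension at most $k$. If $(-1)^k\chi(U)\geq0$, then $\partial U$ is $\qq$-homology cobordant to an aspherical manifold.
\end{proposition}
\begin{proof}
Let $k=3$, and put $a=b_2(U)$ and $b=b_3(U)$. The hypothesis says that $b\geq a+1$. Bases of $H_2(U)$ and $H_3(U)$ are represented by disjoint embedded spheres with trivial normal bundles. Let $U_0\subseteq\inte U$ be the boundary connected sum of their tubular neighborhoods. By excision and duality, $U\setminus\inte U_0$ is a $\qq$-homology cobordism from $\partial U$ to
\[
\partial U_0=\#^a(S^2\times S^4)\,\#\,\#^b(S^3\times S^3).
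\]
The manifold $\#^a(S^2\times S^4)\,\#\,\#^{a+1}(S^3\times S^3)$ has a free circle action \cite{GL72}, and so does $S^3\times S^3$. Thus $\partial U_0$ is a sum of circle bundles along a $5$-ball. There is a smooth aspherical integral homology $4$-sphere \cite{RT05}, and every smooth homology $4$-sphere bounds a contractible manifold \cite{Ke69}. So $S^4$ is homology cobordant to an aspherical manifold, and Proposition~\ref{prop:sum} applies.

Now let $k\geq4$. Put $M=\partial U$, and let $A$ be the image of $H^*(U)\to H^*(M)$. Then $M$ is a simply connected framed boundary. By duality, $A^2=H^2(M)$ and $\dim A^k=b_k(M)/2$. Also $A^{2k}=0$. Proposition~\ref{prop:decomposition}, with $m=k$, gives a sum $M'$ along some $U'\subseteq\rr^{2k-1}$ and a degree one homology isomorphism $M'\to M_\qq$. By Lemma~\ref{lem:cobordant}, $M$ and $M'$ are $\qq$-homology cobordant.

By \eqref{eq:chi} we have $-2\chi(U')=\chi(M)=2\chi(U)$, so $(-1)^{k-1}\chi(U')\geq0$. By induction, $\partial U'$ is $\qq$-homology cobordant to an aspherical manifold. Proposition~\ref{prop:sum} completes the proof.
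\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $M'$ and $U$ be given by Proposition~\ref{prop:decomposition}. The manifolds $M'$ and $M$ have the same Betti numbers outside degree $m$, and $b_m(M')\geq b_m(M)$. Hence
\[
2(-1)^{m-1}\chi(U)=(-1)^m\chi(M')\geq(-1)^m\chi(M)\geq0.
\]
By Proposition~\ref{prop:boundary} with $k=m-1$, and by Proposition~\ref{prop:sum}, $M'$ is $\qq$-homology cobordant to an aspherical manifold $N$. By (R2), the map $M'\to M_\qq$ extends over the cobordism. Its restriction to $N$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $m\geq4$. The intersection form of $M$ is either skew-symmetric, or symmetric and unimodular with signature zero. In both cases there is an isotropic subspace $L\subseteq H^m(M)$ of half the dimension. Apply Theorem~\ref{thm:B} with $A=H^0(M)\oplus L$.

If $m=3$, then $M$ has the rational homotopy type of $\#^b(S^3\times S^3)$ with $b\geq1$, and Proposition~\ref{prop:boundary} applies. If $m=2$, then $M$ is a rational homology sphere, and we can take for $N$ one of the manifolds of \cite{Lu88,RT05}.
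\end{proof}

\section{Applications to manifolds}\label{sec:applications}

\subsection{Prescribed cohomology rings}
In dimension $4k+2$ there is no signature, and Theorem~\ref{thm:A} takes the following form.

\begin{corollary}
Every closed connected oriented manifold of dimension $4k+2\geq6$ with $b_1=b_2=0$ and $\chi\leq0$ has the rational homotopy type of a closed aspherical manifold.
\end{corollary}

In dimensions divisible by four, Theorem~\ref{thm:A} applies for instance to the quaternionic projective spaces $\mathbb{HP}^{2k+1}$. It gives closed aspherical manifolds with rational cohomology ring $\qq[x]/(x^{2k+2})$, where $|x|=4$.

\subsection{Arbitrary Euler characteristic and signature}
Without the numerical hypotheses, the homology added by hyperbolization can be bounded in terms of $\chi$ and $\sigma$ alone.

\begin{corollary}
Let $M$ be a closed connected oriented manifold of dimension $2m\geq8$ with $b_1=b_2=0$. Let $r\geq0$ be the least integer with $(-1)^m\chi(M)+2r\geq0$. Then there are a closed aspherical manifold $N$ and a degree one map $N\to M_\qq$ that is an isomorphism on $H_k$ for $k\neq m$, with
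\[
b_m(N)\leq b_m(M)+2r+|\sigma(M)|.
\]
\end{corollary}
\begin{proof}
The manifold $M_r=M\,\#\,\#^r(S^m\times S^m)$ satisfies $(-1)^m\chi(M_r)\geq0$. Its intersection form is unimodular, so it has an isotropic subspace $L$ of dimension $(b_m(M_r)-|\sigma(M)|)/2$. Apply Theorem~\ref{thm:B} to $M_r$ with $A=H^0(M_r)\oplus L$. Then compose with the map induced by the collapse $M_r\to M$.
\end{proof}

\subsection{Products with a sphere}
After multiplying by one sphere, no hypothesis on $H^2$, on the signature, or on the Euler characteristic is needed.

\begin{corollary}
Let $M$ be a closed connected oriented manifold of dimension $2l\geq4$ with $b_1(M)=0$. Then $M\times S^4$ or $M\times S^6$ has the rational homotopy type of a closed aspherical manifold.
\end{corollary}
\begin{proof}
Choose $j\in\{2,3\}$ with $(-1)^{l+j}\chi(M)\geq0$, and put $m=l+j$. Let $A=H^*(M)\subseteq H^*(M\times S^{2j})$. Then $A$ contains all classes of degree two, and $A^{2m}=0$. We have
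\[
H^m(M\times S^{2j})\cong H^{l+j}(M)\oplus H^{l-j}(M),
\]
and the two summands are dual. So $A^m$ has half the dimension, and Theorem~\ref{thm:B} applies.
\end{proof}

\end{document}
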